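\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Leg}{\mathcal{L}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\iprod}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\spn}{span}


\begin{document}

\title{A combinatorial Santal\'o inequality and Kalai's flag conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Santal\'o inequality in which the upper bound depends only on the
face lattice. For every centrally symmetric polytope $P\subseteq\R^n$,
\[
|P|\,|P^\circ|\le \frac{2^n}{(n!)^2}\,\Fl(P),
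\]
where $\Fl(P)$ is the number of complete flags of faces of $P$, and equality
holds exactly for Hanner polytopes. This settles a conjecture attributed to
Freij, Henze, Schmitt and Ziegler. Combined with the recent solution of the
symmetric Mahler conjecture, it yields Kalai's flag conjecture together with
all its equality cases. We also obtain sharp versions for polytopes without
symmetry and for the Legendre transform, and an asymptotically sharp version
for the polarity transform.
\end{abstract}

\maketitle

\section{Introduction and main results}

We write $\iprod{\cdot}{\cdot}$ for the scalar product of $\R^n$, $B_2^n$ for
its unit ball and $|K|$ for the volume of a set $K$. A convex body $K$ having
the origin as an interior point has a polar body
\[
K^\circ=\{y\in\R^n:\ \iprod xy\le1\ \text{ for all }x\in K\}.
\]
When $K$ is centrally symmetric, by which we always mean $K=-K$, the range of
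the volume product is
\begin{equation}\label{eq:classical}
\frac{4^n}{n!}\le |K|\,|K^\circ|\le |B_2^n|^2 .
\end{equation}
The upper bound is Santal\'o's inequality \cite{Santalo}. The lower bound was
conjectured by Mahler. It was obtained up to a factor $c^n$ by Bourgain and
Milman \cite{BM} and up to a factor $(\pi/4)^{n-1}$ by Kuperberg
\cite{Kuperberg}, and it is proved in the recent preprint \cite{OpenAI}. It is
attained by the \emph{Hanner polytopes}, which are the polytopes built from
centered segments by Cartesian products, polarity and invertible linear maps.

Hanner polytopes are also the subject of a combinatorial extremal problem.
In this note faces are nonempty, a polytope is a face of itself, and a polytope
in $\R^n$ is $n$-dimensional unless we say otherwise. A \emph{flag} of $P$ is a
chain of faces $F_0\subset F_1\subset\dots\subset F_n=P$ with $\dim F_j=j$. We
denote the number of flags by $\Fl(P)$. Both $\Fl(P)/n!$ and
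$n!\,|P||P^\circ|$ are invariant under polarity and multiplicative under
Cartesian products, so a Hanner polytope has $2^nn!$ flags.
\emph{Kalai's flag conjecture} states that no centrally symmetric polytope has
fewer; see \cite{Kalai,SZ}. For simple and for simplicial polytopes this
follows from a theorem of B\'ar\'any and Lov\'asz \cite{BL}. Faifman, Vernicos
and Walsh \cite{FVW} proved it for unconditional polytopes, and Chor
\cite{Chor} for locally anti-blocking ones.

The two problems have long been suspected to be related. In \cite{FVW} they
appear as the limits, for small and for large radius, of one conjecture on
volumes of balls in Funk geometry. A conjecture attributed to Freij, Henze,
Schmitt and Ziegler (cf.\ \cite{FHSZ,FVW}) proposes a direct link: when both
are divided by their values for the cube, the volume product of a centrally
symmetric polytope is at most its number of flags. We prove this conjecture and
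determine the cases of equality.

\begin{thm}\label{thm:sym}
Let $P\subseteq\R^n$ be a centrally symmetric polytope. Then
\[
|P|\,|P^\circ|\le\frac{2^n}{(n!)^2}\,\Fl(P),
\]
with equality if and only if $P$ is a Hanner polytope.
\end{thm}

Theorem \ref{thm:sym} and the lower bound in \eqref{eq:classical} give
$2^nn!\le 2^{-n}(n!)^2|P||P^\circ|\le\Fl(P)$. If $\Fl(P)=2^nn!$, then the
second inequality is an equality. Hence:

\begin{cor}\label{cor:Kalai}
A centrally symmetric polytope in $\R^n$ has at least $2^nn!$ flags, and it has
exactly $2^nn!$ flags if and only if it is a Hanner polytope.
\end{cor}

This corollary is the only place where we rely on \cite{OpenAI}, and we need
only the inequality proved there, not its equality cases. With Kuperberg's
bound in its place one gets $\Fl(P)\ge(\pi/4)^{n-1}2^nn!$.

Without symmetry there are two sharp inequalities. The first contains the
inequality of Theorem \ref{thm:sym}, and the second is its counterpart with the
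simplex in the role of the cube.

\begin{thm}\label{thm:gen}
Let $P\subseteq\R^n$ be a polytope.
\begin{enumerate}
\item[(a)] We have
\[
|P|\,|(P-P)^\circ|\le\frac{1}{(n!)^2}\,\Fl(P).
\]
Equality holds if and only if, for each face $F$ of $P$, every affine function
$F\to[0,1]$ extends to an affine function $P\to[0,1]$.
\item[(b)] If the centroid of $P$ is the origin, then
\[
|P|\,|P^\circ|\le\frac{(n+1)^{n+1}}{(n!)^2}\cdot\frac{\Fl(P)}{(n+1)!},
\]
with equality if and only if $P$ is a simplex.
\end{enumerate}
\end{thm}

Santal\'o's inequality has functional forms for two dualities. For the Legendre
transform $\Leg\varphi(y)=\sup_x[\iprod xy-\varphi(x)]$ one has
$\int e^{-\varphi}\int e^{-\Leg\varphi}\le(2\pi)^n$. This was shown by Ball
\cite{Ball} for even convex $\varphi$, and by Artstein, Klartag and Milman
\cite{AKM} whenever $e^{-\varphi}$ has its barycenter at the origin. The second
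duality, studied by Artstein-Avidan and Milman \cite{AM}, acts on
\emph{geometric} convex functions, that is, lower semi-continuous convex
$\varphi:\R^n\to[0,\infty]$ with $\varphi(0)=0$. It is the polarity transform
\[
\varphi^\circ(y)=\inf\{s>0:\ \iprod xy\le1+s\varphi(x)\ \text{ for all }x\in\R^n\}.
\]
Artstein-Avidan and Slomka \cite{AS} proved that
$\int e^{-\varphi}\int e^{-\varphi^\circ}\le(n!\,|B_2^n|)^2(1+C/n)$ for even
$\varphi$.

Each of these inequalities has a combinatorial form. A convex function
$\varphi:\R^n\to\R\cup\{\infty\}$ is \emph{polyhedral} if its epigraph is an
intersection of finitely many closed half-spaces. Its \emph{cells} are the
nonempty sets on which one of the functions $\iprod{\cdot}{y}-\varphi$ attains
its maximum. They are the projections to $\R^n$ of those faces of the epigraph
which contain no vertical ray. Let $\Fl(\varphi)$ be the number of chains of
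cells $S_0\subset\dots\subset S_n$ with $\dim S_j=j$. For example, the gauge
$\|\cdot\|_P$ of a polytope $P$ satisfies $\Fl(\|\cdot\|_P)=\Fl(P)$.

\begin{thm}\label{thm:fun}
Let $\varphi$ be a polyhedral convex function on $\R^n$ with
$0<\int e^{-\varphi}<\infty$.
\begin{enumerate}
\item[(a)] If $\varphi$ is even, then
$\displaystyle\int e^{-\varphi}\int e^{-\Leg\varphi}\le\frac{2^n}{n!}\,\Fl(\varphi)$.
\item[(b)] If $\int xe^{-\varphi(x)}dx=0$, then
$\displaystyle\int e^{-\varphi}\int e^{-\Leg\varphi}\le\frac{e^n}{n!}\,\Fl(\varphi)$.
\item[(c)] If $\varphi$ is even and geometric, then
$\displaystyle\int e^{-\varphi}\int e^{-\varphi^\circ}\le2^n\,\Fl(\varphi)\Big(1+\frac4n\Big)$.
\end{enumerate}
\end{thm}

The gauge of a Hanner polytope gives equality in (a), and gives the value
$2^n\Fl(\varphi)$ in (c). The function equal to $x_1+\dots+x_n$ on
$[-1,\infty)^n$, and to $\infty$ elsewhere, gives equality in (b). We do not
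know whether the factor $1+4/n$ can be removed.

All these results come from one exact integral formula for the number of flags,
equation \eqref{eq:identity} below. Flags were known to govern certain volumes
asymptotically: those of floating bodies, by Sch\"utt \cite{Schutt}, and those
of large Funk balls, by \cite{FVW}. Our formula involves no limit. It uses the
classical pulling triangulations (see \cite{Stanley}), with the vertices
ordered by a variable affine function. The idea of dissecting one factor of
$P\times P^\circ$ into simplices which depend on a point of the other factor
is, to our knowledge, also the geometric starting point of \cite{OpenAI}, where
other dissections lead to a bound in the opposite direction.

Section \ref{sec:prelim} describes the triangulations and the change of
variables attached to a flag. In Section \ref{sec:gen} we derive the formula
and prove Theorem \ref{thm:gen}, as two separate propositions. Theorem
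\ref{thm:sym} is proved in Section \ref{sec:sym}, and Theorem \ref{thm:fun} in
Section \ref{sec:fun}.

\section{Preliminary facts}\label{sec:prelim}

\subsection{The triangulation induced by an affine function}

Let $Q$ be a $k$-dimensional polytope. Call an affine function $\ell$
\emph{generic} if it takes distinct values at the vertices of $Q$. In that case
every face $F$ has a unique vertex $v_\ell(F)$ at which $\ell|_F$ is maximal. We
say that a flag $\f=(F_0,\dots,F_k)$ of $Q$ is \emph{$\ell$-increasing} if
\[
\max_{F_0}\ell<\max_{F_1}\ell<\dots<\max_{F_k}\ell,
\]
and for generic $\ell$ we put
$\sigma_\f(\ell)=\conv\{v_\ell(F_0),\dots,v_\ell(F_k)\}$.

\begin{lem}\label{lem:pull}
Let $\ell$ be generic. As $\f$ runs over the $\ell$-increasing flags of $Q$,
the sets $\sigma_\f(\ell)$ are $k$-dimensional simplices which cover $Q$ and
have pairwise disjoint relative interiors.
\end{lem}

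\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. The pyramids with apex
$v_\ell(Q)$ over the facets which do not contain $v_\ell(Q)$ cover $Q$ and have
disjoint relative interiors. These facets are exactly the facets $F$ with
$\max_F\ell<\max_Q\ell$. Apply the induction hypothesis to each of them.
\end{proof}

\subsection{Coordinates attached to a flag}

Suppose now that the $k$-dimensional polytope $Q$ lies in $\R^{k+1}$ and that
$0\notin\aff Q$. Every affine function on $Q$ is then the restriction of
$\iprod{\cdot}{y}$ for a unique $y\in\R^{k+1}$, and we identify it with $y$.
Write $h_F(y)=\max_{x\in F}\iprod xy$. For a flag $\f=(F_0,\dots,F_k)$ define
\[
H_\f(y)=\big(h_{F_0}(y),\dots,h_{F_k}(y)\big),\qquad
W=\{t\in\R^{k+1}:\ t_0<\dots<t_k\},\qquad U_\f=H_\f^{-1}(W).
\]
Thus $U_\f$ is the open set of those $y$ for which $\f$ is $y$-increasing.

\begin{lem}\label{lem:bij}
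For every flag $\f$, the map $H_\f:U_\f\to W$ is a bijection.
\end{lem}

\begin{proof}
Let $V_j$ be the set of vertices of $F_j$ which are not in $F_{j-1}$, with
$V_0=F_0$. The space $E_j=\spn F_j$ has dimension $j+1$, and for $j\ge1$ its
hyperplane $E_{j-1}$ supports $F_j$ along $F_{j-1}$. Hence there is an
orthonormal basis $e_0,\dots,e_k$ with $E_j=\spn\{e_0,\dots,e_j\}$ and
$\iprod v{e_j}>0$ for all $v\in V_j$.

Fix $t\in W$. We solve $H_\f(y)=t$ for $y=\sum y_ie_i$ one coordinate at a
time, noting that $h_{F_j}(y)$ depends only on $y_0,\dots,y_j$. Suppose that
$y_0,\dots,y_{j-1}$ solve the first $j$ equations. If $j\ge1$, the maximum over
$F_{j-1}$ equals $t_{j-1}<t_j$. So, for any $j\ge0$, the equation
$h_{F_j}(y)=t_j$ is equivalent to
\[
\max_{v\in V_j}\Big[\sum_{i<j}y_i\iprod v{e_i}+y_j\iprod v{e_j}\Big]=t_j .
\]
As a function of $y_j$, the left hand side is a maximum of finitely many affine
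functions with positive slopes. It is therefore a bijection of $\R$, and there
is exactly one solution $y_j$.
\end{proof}

For generic $y$ let $D_\f(y)=|\det(v_y(F_0),\dots,v_y(F_k))|$.

\begin{prop}\label{prop:change}
For every flag $\f$ and every Borel function $g:W\to[0,\infty]$,
\[
\int_{U_\f}D_\f(y)\,g(H_\f(y))\,dy=\int_Wg(t)\,dt .
\]
\end{prop}

\begin{proof}
The hyperplanes $(v-v')^\perp$, where $v\ne v'$ are vertices of $Q$, cut
$\R^{k+1}$ into finitely many open chambers. On a chamber the vertices
$v_y(F_j)$ and the order of their values do not depend on $y$. Thus each
chamber is either contained in $U_\f$ or disjoint from it, and on it $H_\f$ is
the linear map with rows $v_y(F_0),\dots,v_y(F_k)$, whose Jacobian is $D_\f$.
The map $H_\f$ is Lipschitz, so it sends the hyperplanes to a null set. The
claim now follows from Lemma \ref{lem:bij}, by a linear change of variables in
each chamber.
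\end{proof}

\section{Santal\'o inequalities for general polytopes}\label{sec:gen}

Let $P\subseteq\R^n$ be a polytope. We apply Section \ref{sec:prelim} to
$Q=P\times\{1\}\subseteq\R^{n+1}$. A point $(\xi,s)\in\R^n\times\R$ corresponds
to the affine function $\ell(x)=\iprod x\xi+s$ on $P$, and we write
$d\ell=d\xi\,ds$. Here $D_\f(\ell)=n!\,|\sigma_\f(\ell)|$. Summing Proposition
\ref{prop:change} over all flags of $P$ gives
\begin{equation}\label{eq:identity}
n!\int_{\R^{n+1}}\ \sum_{\f:\ \ell\in U_\f}|\sigma_\f(\ell)|\;g(H_\f(\ell))\,d\ell
=\Fl(P)\int_Wg(t)\,dt
\end{equation}
for every Borel function $g\ge0$. By Lemma \ref{lem:pull}, for almost every
$\ell$ the simplices in this sum tile $P$. The coordinates of $H_\f(\ell)$ are
the values of $\ell$ at the vertices of $\sigma_\f(\ell)$, and the last one is
$\max_P\ell$.

We say that $P$ has the \emph{extension property} if, for each face $F$, every
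affine function $F\to[0,1]$ extends to an affine function $P\to[0,1]$. After
rescaling, this says that every affine function on a face has an affine
extension to $P$ with the same range.

\begin{prop}\label{prop:diff}
Every polytope $P\subseteq\R^n$ satisfies $(n!)^2|P||(P-P)^\circ|\le\Fl(P)$,
with equality if and only if $P$ has the extension property.
\end{prop}

\begin{proof}
Let $\Omega\subseteq\R^{n+1}$ be the compact convex set of affine functions
$\ell$ with $0\le\ell\le1$ on $P$. The range of $\iprod\cdot\xi$ on $P$ is an
interval of length $h_{P-P}(\xi)$, so
\[
|\Omega|=\int_{\R^n}\big(1-h_{P-P}(\xi)\big)_+d\xi=\frac{|(P-P)^\circ|}{n+1}.
\]
In \eqref{eq:identity} let $g$ be the indicator of $(0,1)^{n+1}$. The right
hand side is $\Fl(P)/(n+1)!$. For generic $\ell$ in the interior of $\Omega$ we
have $g(H_\f(\ell))=1$ for all $\f$, and the sum on the left equals $|P|$.
Therefore
\[
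\frac{\Fl(P)}{(n+1)!}=\frac{n!\,|P|\,|(P-P)^\circ|}{n+1}
+n!\sum_\f\int_{O_\f}|\sigma_\f(\ell)|\,d\ell ,
\]
where $O_\f=\{\ell\in U_\f\setminus\Omega:\ H_\f(\ell)\in(0,1)^{n+1}\}$. This
proves the inequality. The sets $O_\f$ are open and the integrands are positive
almost everywhere, so equality holds if and only if every $O_\f$ is empty.

Assume that every $O_\f$ is empty. Let $F$ be a $k$-dimensional face and let
$\ell:F\to(0,1)$ be affine and generic for $F$. By Lemma \ref{lem:pull}, $F$
has an $\ell$-increasing flag $(F_0,\dots,F_k)$. Complete it to a flag $\f$ of
$P$. Put $t_j=\max_{F_j}\ell$ for $j\le k$, and choose the remaining
coordinates so that $t_k<\dots<t_n<1$. By Lemma \ref{lem:bij} there is
$\tilde\ell\in U_\f$ with $H_\f(\tilde\ell)=t$, and $\tilde\ell\in\Omega$
because $O_\f$ is empty. The injectivity in Lemma \ref{lem:bij}, applied to
$F\times\{1\}$ in its linear span, gives $\tilde\ell|_F=\ell$. The functions
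$\ell$ just considered are dense among the affine functions $F\to[0,1]$. Since
$\Omega$ is compact, $P$ has the extension property.

Conversely, assume the extension property. Let $\ell\in U_\f$ and
$t=H_\f(\ell)$. We show by induction on $j$ that $\ell(F_j)=[t_0,t_j]$; the
case $j=n$ implies that $O_\f$ is empty. The claim is clear for $j=0$. If it
holds for $j-1$, choose an affine function $\ell'$ which agrees with $\ell$ on
$F_{j-1}$ and satisfies $\ell'(P)=[t_0,t_{j-1}]$. The difference $\ell-\ell'$
vanishes on the facet $F_{j-1}$ of $F_j$, so it does not change sign on $F_j$.
It is positive at a point of $F_j$ where $\ell=t_j$. Thus
$\ell\ge\ell'\ge t_0$ on $F_j$, as needed.
\end{proof}

\begin{prop}\label{prop:centroid}
Let $P\subseteq\R^n$ be a polytope with centroid at the origin. Then
\[
\frac{(n!)^2}{(n+1)^{n+1}}\,|P|\,|P^\circ|\le\frac{\Fl(P)}{(n+1)!},
\]
with equality if and only if $P$ is a simplex.
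\end{prop}

\begin{proof}
In \eqref{eq:identity} let $g(t)=e^{t_0+\dots+t_n}$ if $t_n\le0$, and $g(t)=0$
otherwise. Then $\int_Wg=1/(n+1)!$. Let $c_\f(\ell)$ be the centroid of
$\sigma_\f(\ell)$. The coordinates of $H_\f(\ell)$ add up to
$(n+1)\ell(c_\f(\ell))$, so
\[
\frac{\Fl(P)}{(n+1)!}=n!\int_{\{\max_P\ell\le0\}}\ \sum_{\f:\ \ell\in U_\f}
|\sigma_\f(\ell)|\,e^{(n+1)\ell(c_\f(\ell))}\,d\ell .
\]
Since the simplices tile $P$, we have $\sum|\sigma_\f(\ell)|=|P|$ and
$\sum|\sigma_\f(\ell)|\,c_\f(\ell)=0$. By Jensen's inequality the integrand is
at least $|P|\,e^{(n+1)\ell(0)}$. For $s>0$, the function $\iprod\cdot\xi-s$ is
non-positive on $P$ exactly when $\xi\in sP^\circ$. Hence
\[
\frac{\Fl(P)}{(n+1)!}\ge n!\,|P|\int_0^\infty e^{-(n+1)s}s^n|P^\circ|\,ds
=\frac{(n!)^2}{(n+1)^{n+1}}\,|P|\,|P^\circ| .
\]

If $P$ is a simplex, the sum has a single term and equality holds. Conversely,
suppose that equality holds. Take a nonempty open set of generic functions
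$\ell$, negative on $P$, on which the triangulation is constant. By strict
convexity of the exponential, the centroid $c$ of each of its simplices
satisfies $\ell(c)=\ell(0)$ for almost every $\ell$ in this set, and so $c=0$.
The simplices have disjoint interiors, so there is only one of them, and $P$ is
a simplex.
\end{proof}

Propositions \ref{prop:diff} and \ref{prop:centroid} together form Theorem
\ref{thm:gen}.

\section{Santal\'o inequality for centrally symmetric polytopes}\label{sec:sym}

If $P=-P$, then $|(P-P)^\circ|=2^{-n}|P^\circ|$, and Proposition
\ref{prop:diff} gives the inequality of Theorem \ref{thm:sym}. A Hanner
polytope has volume product $4^n/n!$ and $2^nn!$ flags, so it gives equality.
To complete the proof of Theorem \ref{thm:sym} we must show that no other
centrally symmetric polytope has the extension property. We use the following
classical characterization.

\begin{fact}[Hanner \cite{Hanner}, Hansen and Lima \cite{HL}]
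Let $P$ be a centrally symmetric polytope. Suppose that any two disjoint faces
of $P$ lie in two distinct parallel supporting hyperplanes. Then $P$ is a
Hanner polytope.
\end{fact}

Hanner showed that under this hypothesis any three pairwise intersecting
translates of $P$ have a common point. Hansen and Lima showed that a finite
dimensional normed space whose unit ball has that intersection property is
obtained from the real line by forming $\ell_1$-sums and $\ell_\infty$-sums.

\begin{prop}\label{prop:Hanner}
A centrally symmetric polytope $P$ with the extension property is a Hanner
polytope.
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{eq:section}
P\cap\spn F=\conv(F\cup-F)\qquad\text{for every face }F\ne P .
\end{equation}
One inclusion is obvious. For the other it suffices, by separation, to show
that a linear functional $y$ with $|y|\le1$ on $F$ satisfies $|y|\le1$ on
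$P\cap\spn F$. Write $y(F)=[c-w,c+w]$, so that $|c|+w\le1$. Let $\ell$ be an
affine extension of $y|_F$ with $\ell(P)=[c-w,c+w]$. Since $P$ is symmetric,
$\ell=c+z$, where $z$ is linear and $|z|\le w$ on $P$. Choose a linear
functional $b$ with $b=1$ on $F$ and $|b|\le1$ on $P$. The linear functional
$cb+z$ agrees with $y$ on $F$, hence on $\spn F$, and its absolute value on $P$
is at most $|c|+w\le1$. This proves \eqref{eq:section}.

Now let $F$ and $G$ be disjoint faces. Enlarging $F$, we may assume that it is
maximal among the faces disjoint from $G$. We show that $F$ is a facet and that
$G\subseteq-F$, which verifies the hypothesis of the Fact.

Let $F^1,\dots,F^m$ be the faces of dimension $\dim F+1$ which contain $F$. By
maximality we may pick $w_i\in G\cap F^i$, and $w_i\notin\aff F$. Fix $p$ in
the relative interior of $F$, and put $L=\spn(F-p)$. The cone generated by
$P-p$ has lineality space $L$. Its quotient by $L$ is a pointed cone, whose
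extreme rays correspond to the faces $F^i$ and are generated by the vectors
$w_i-p$. Since $-p\in P-p$, we can write
\[
-p=u+\sum_{i=1}^m\lambda_i(w_i-p),\qquad u\in L,\quad\lambda_i\ge0 .
\]
Here $\Lambda=\sum\lambda_i$ is positive, because $0\notin\aff F$. The point
\[
q=\frac1\Lambda\sum_{i=1}^m\lambda_iw_i=\frac{(\Lambda-1)p-u}{\Lambda}
\]
lies in $G\cap\spn F$. By \eqref{eq:section} it is a convex combination of a
point of $F$ and a point of $-F$. As $G$ is a face disjoint from $F$, the first
of these has weight zero, and so $q\in-F$.

Take $i$ with $\lambda_i>0$. Since $-F$ is a face, $w_i\in-F$. Thus $F^i$
contains both $w_i$ and $-w_i$, hence the origin, and so $F^i=P$. This means
that $F$ is a facet. Now \eqref{eq:section} reads $P=\conv(F\cup-F)$, so every
vertex of $P$ lies in $F$ or in $-F$. Consequently $G\subseteq-F$.
\end{proof}

The inequality of Theorem \ref{thm:sym} in fact holds for the whole
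distribution of $\iprod xy$ on $P\times P^\circ$.

\begin{prop}\label{prop:kernel}
Let $P\subseteq\R^n$ be a centrally symmetric polytope and let $C=[-1,1]^n$.
For every Borel function $\kappa:[-1,1]\to[0,\infty]$,
\[
\int_{P^\circ}\int_P\kappa(\iprod xy)\,dx\,dy\le
\frac{\Fl(P)}{2^nn!}\int_{C}\int_{C^\circ}\kappa(\iprod xy)\,dx\,dy .
\]
\end{prop}

\begin{proof}
This time we apply Section \ref{sec:prelim} to the facets of $P$, with
$k=n-1$. Altogether they have $\Fl(P)$ flags. For $t\in C$ put
\[
g(t)=\int_{\{\lambda\in[0,\infty)^n:\ \sum\lambda_j\le1\}}\kappa(\iprod\lambda t)\,d\lambda,
\]
and put $g=0$ outside $C$. Let $y\in P^\circ$ be generic. Then $H_\f(y)\in C$
for every flag $\f$ of a facet. The simplices $\conv(\{0\}\cup\sigma_\f(y))$
with $y\in U_\f$ tile $P$, and hence
\[
\int_P\kappa(\iprod xy)\,dx=\sum_{\f:\ y\in U_\f}D_\f(y)\,g(H_\f(y)).
\]
By Proposition \ref{prop:change}, the integral of this expression over
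$P^\circ$ is at most $\Fl(P)\int_Wg$. Permuting the coordinates and changing
their signs shows that
$2^nn!\int_Wg=\int_C\int_{C^\circ}\kappa(\iprod xy)\,dx\,dy$.
\end{proof}

\begin{rem*}
Take $\kappa(s)=r^n(1-rs)^{-n-1}$ with $0<r<1$, and use the value for the cube
computed in \cite{FVW}. This bounds the volume of every centered Funk ball of
$P$:
\[
\int_{rP}|(P-x)^\circ|\,dx\le\frac{\Fl(P)}{(n!)^2}\Big(\log\frac{1+r}{1-r}\Big)^n .
\]
By \cite[Theorem 1.2]{FVW} the ratio of the two sides tends to $1$ as $r\to1$.
So the constant in Proposition \ref{prop:kernel} is optimal for each individual
polytope $P$.
\end{rem*}

\section{Santal\'o inequalities for the Legendre and polarity transforms}\label{sec:fun}

In this section $\varphi$ is polyhedral and $0<\int e^{-\varphi}<\infty$. In
particular $\varphi$ is finite on an open set and grows at least linearly at
infinity. We pass from bodies to functions by adding many dimensions, as in
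\cite{AKM,FM}. For a positive integer $N>\min\varphi$ and a polytope
$Q\subseteq\R^N$ with the origin in its interior, consider the polytope
\[
K=K(\varphi,Q)=\Big\{(x,z)\in\R^n\times\R^N:\ \frac{\varphi(x)}N+\|z\|_Q\le1\Big\}.
\]
The new ingredient is a count of its flags.

\begin{lem}\label{lem:count}
There is a constant $C_\varphi$, independent of $N$ and $Q$, such that
\[
\Fl(K)\le\Fl(Q)\left[\Fl(\varphi)\binom{N+n}{n}+C_\varphi\binom{N+n-1}{n-1}\right].
\]
\end{lem}

\begin{proof}
Let $X=\{\varphi\le N\}$, and let $\rho=1-\varphi/N$, a non-negative concave
function on $X$. Let $\mathcal A$ be the family of projections to $\R^n$ of the
faces of the polytope $\{(x,t):\varphi(x)\le t\le N\}$. The number
$\#\mathcal A$ is bounded independently of $N$.

The face of $K$ on which the functional $(\xi,\zeta)$ is maximal is
\[
\{(x,z):\ x\in A,\ z\in\rho(x)G\},
\]
where $G$ is the face of $Q$ on which $\zeta$ is maximal, and $A\in\mathcal A$
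is the set of maximizers of $\iprod\cdot\xi+h_Q(\zeta)\rho$ on $X$. Call this
face \emph{flat} if $\rho=0$ on $A$; its dimension is then $\dim A$. If it is
not flat, then $\rho>0$ on the relative interior of $A$, the face determines
$G$, and its dimension is $\dim A+\dim G$.

Suppose that the face is not flat and that $G\ne Q$. Then $h_Q(\zeta)>0$, so
$A$ is the set of maximizers on $X$ of $\iprod\cdot y-\varphi$, where
$y=N\xi/h_Q(\zeta)$. One of these maximizers has $\varphi<N$, and by convexity
of $\varphi$ it is a maximizer on all of $\R^n$. It follows that $A=S\cap X$
for a cell $S$ with $\dim S=\dim A$. We call such a set $A$ a
\emph{truncated cell}. It contains a relative interior point of $S$, so an
inclusion between truncated cells implies the same inclusion between the cells.

Consider a flag $K_0\subset\dots\subset K_{N+n}$ of $K$, with data $(A_j,G_j)$.
Its flat faces, if there are any, form an initial segment. If $K_{j-1}$ is flat
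and $K_j$ is not, then $A_{j-1}$ lies in the relative boundary of $A_j$. Hence
$\dim A_j>\dim A_{j-1}$ and $G_j$ is a vertex. We take this vertex as $G_i$ for
all the flat faces $K_i$. Now both $(A_j)$ and $(G_j)$ are nested, and
$\dim A_j+\dim G_j=j$ for every $j$. Call the step from $j-1$ to $j$
\emph{horizontal} if it raises $\dim A_j$. There are $n$ horizontal steps, and
every step which starts at a flat face is one of them. The other $N$ steps
trace out a flag of $Q$.

Nested truncated cells of equal dimension coincide. So $A_j$ can change only at
a horizontal step, or at the single step in which $G_j$ becomes $Q$. The flag
of $K$ is therefore determined by a flag of $Q$, the set of horizontal steps,
and a list of $n+2$ members of $\mathcal A$.

If neither the first nor the last step is horizontal, then no face of the flag
is flat, and $G_j\ne Q$ for $j<N+n$. The list then consists of the truncations
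of a chain of cells $S_0\subset\dots\subset S_n$ with $\dim S_i=i$, followed by
$X$. There are at most $\Fl(\varphi)$ such lists. The number of the remaining
choices for the set of horizontal steps is at most $2\binom{N+n-1}{n-1}$. The
lemma follows, with $C_\varphi$ any upper bound for $2(\#\mathcal A)^{n+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fun}]
We prove (a) and (b) together. In case (a) let $Q=[-1,1]^N$ and
$a_d=2^d/(d!)^2$. In case (b) let $Q\subseteq\R^N$ be a simplex with centroid
at the origin, and let $a_d=(d+1)^d/(d!)^3$. In both cases
$|Q||Q^\circ|=a_N\Fl(Q)$.

Since $(1-\varphi/N)_+^N\le e^{-\varphi}$, dominated convergence gives
\begin{equation}\label{eq:volK}
\frac{|K|}{|Q|}=\int_{\R^n}\Big(1-\frac\varphi N\Big)_+^N\longrightarrow\int_{\R^n}e^{-\varphi}
\qquad(N\to\infty).
\end{equation}
For the same reason the centroid of $K$ is $(x_N,0)$ with $x_N\to0$. Let
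$\varphi_N=\varphi(\cdot+x_N)$ and $\tilde K=K-(x_N,0)=K(\varphi_N,Q)$. In case
(a) we have $x_N=0$, and $\tilde K$ is centrally symmetric. By Theorem
\ref{thm:sym} or Theorem \ref{thm:gen}(b), together with Lemma \ref{lem:count},
\begin{equation}\label{eq:upper}
\frac{|\tilde K||\tilde K^\circ|}{|Q||Q^\circ|}\le
\frac{a_{N+n}}{a_N}\cdot\frac{\Fl(K)}{\Fl(Q)}\le
\frac{a_{N+n}}{a_N}\cdot\frac{N^n}{n!}\big(\Fl(\varphi)+o(1)\big).
\end{equation}

Next we bound $|\tilde K^\circ|$ from below. The origin is interior to
$\tilde K$, so $\Leg\varphi_N\ge-\varphi_N(0)>-N$. For $(x,z)\in\tilde K$,
$y\in\R^n$ and $\zeta\in\R^N$ we have
\[
\frac{h_Q(\zeta)}N\iprod xy+\iprod z\zeta
\le h_Q(\zeta)\Big(1+\frac{\iprod xy-\varphi_N(x)}N\Big).
\]
Thus $(h_Q(\zeta)y/N,\zeta)\in\tilde K^\circ$ whenever
$h_Q(\zeta)\le r(y):=(1+\Leg\varphi_N(y)/N)^{-1}$. By Fubini's theorem,
\[
|\tilde K^\circ|\ge\int_{\R^n}\int_{r(y)Q^\circ}\Big(\frac{h_Q(\zeta)}N\Big)^nd\zeta\,dy
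=\frac{|Q^\circ|}{N^n}\cdot\frac N{N+n}\int_{\R^n}\Big(1+\frac{\Leg\varphi_N(y)}N\Big)^{-N-n}dy .
\]
As $\Leg\varphi_N(y)=\Leg\varphi(y)-\iprod{x_N}y$, the last integrand tends to
$e^{-\Leg\varphi(y)}$. Fatou's lemma, \eqref{eq:volK} and \eqref{eq:upper}
yield
\[
\int e^{-\varphi}\int e^{-\Leg\varphi}\le
\frac{\Fl(\varphi)}{n!}\,\lim_{N\to\infty}\frac{N^{2n}a_{N+n}}{a_N}.
\]
The limit equals $2^n$ in case (a) and $e^n$ in case (b).

Part (c) follows from (a) once we show that, for geometric $\varphi$,
\begin{equation}\label{eq:compare}
\int e^{-\varphi^\circ}\le n!\Big(1+\frac4n\Big)\int e^{-\Leg\varphi}.
\end{equation}
Comparisons of this kind are studied in detail by Florentin and Segal
\cite{FS}; we include a short argument. Put $I=\int e^{-\Leg\varphi}$, so that
$|\{\Leg\varphi\le t\}|\le e^tI$ for every $t$. As noted in \cite{AS}, the
definitions give
\[
\{\varphi^\circ\le s\}=s\,\{\Leg\varphi\le1/s\}\qquad(s>0).
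\]
For $s\le1$ this set is contained in $\{\Leg\varphi\le1\}$, because
$\Leg\varphi$ is convex and vanishes at the origin. Its volume is then at most
$eI$. For $s\ge1$ its volume is at most $s^ne^{1/s}I\le s^n(1+(e-1)/s)I$. Hence
\[
\int e^{-\varphi^\circ}=\int_0^\infty e^{-s}\,|\{\varphi^\circ\le s\}|\,ds
\le\big[(e-1)+n!+(e-1)(n-1)!\big]\,I .
\]
Since $2(e-1)<4$, this proves \eqref{eq:compare}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. Artstein, B. Klartag and V. Milman, \emph{The Santal\'o point
of a function, and a functional form of the Santal\'o inequality}, Mathematika
\textbf{51} (2004), 33--48.

\bibitem{AM} S. Artstein-Avidan and V. Milman, \emph{Hidden structures in the
class of convex functions and a new duality transform}, J. Eur. Math. Soc.
\textbf{13} (2011), 975--1004.

\bibitem{AS} S. Artstein-Avidan and B. A. Slomka, \emph{A note on Santal\'o
inequality for the polarity transform and its reverse}, Proc. Amer. Math. Soc.
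\textbf{143} (2015), 1693--1704; arXiv:1303.3114.

\bibitem{Ball} K. Ball, \emph{Isometric problems in $\ell_p$ and sections of
convex sets}, Ph.D. thesis, University of Cambridge, 1986.

\bibitem{BL} I. B\'ar\'any and L. Lov\'asz, \emph{Borsuk's theorem and the
number of facets of centrally symmetric polytopes}, Acta Math. Acad. Sci.
Hungar. \textbf{40} (1982), 323--329.

\bibitem{BM} J. Bourgain and V. Milman, \emph{New volume ratio properties for
convex symmetric bodies in $\R^n$}, Invent. Math. \textbf{88} (1987), 319--340.

\bibitem{Chor} A. Chor, \emph{Kalai's flag conjecture for locally anti-blocking
polytopes}, preprint, 2025.

\bibitem{FVW} D. Faifman, C. Vernicos and C. Walsh, \emph{Volume growth of Funk
geometry and the flags of polytopes}, Geom. Topol. \textbf{29} (2025),
3773--3811; arXiv:2306.09268.

\bibitem{FS} D. I. Florentin and A. Segal, \emph{A Santal\'o-type inequality
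for the $\mathcal J$ transform}, arXiv:1910.10260.

\bibitem{FM} M. Fradelizi and M. Meyer, \emph{Some functional inverse Santal\'o
inequalities}, Adv. Math. \textbf{218} (2008), 1430--1452.

\bibitem{FHSZ} R. Freij, M. Henze, M. W. Schmitt and G. M. Ziegler, \emph{Face
numbers of centrally symmetric polytopes produced from split graphs}, Electron.
J. Combin. \textbf{20} (2013), no. 2, Paper 32.

\bibitem{Hanner} O. Hanner, \emph{Intersections of translates of convex
bodies}, Math. Scand. \textbf{4} (1956), 65--87.

\bibitem{HL} A. B. Hansen and \AA. Lima, \emph{The structure of finite
dimensional Banach spaces with the 3.2. intersection property}, Acta Math.
\textbf{146} (1981), 1--23.

\bibitem{Kalai} G. Kalai, \emph{The number of faces of centrally-symmetric
polytopes}, Graphs Combin. \textbf{5} (1989), 389--391.

\bibitem{Kuperberg} G. Kuperberg, \emph{From the Mahler conjecture to Gauss
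linking integrals}, Geom. Funct. Anal. \textbf{18} (2008), 870--892.

\bibitem{OpenAI} OpenAI, \emph{The symmetric Mahler conjecture and its equality
cases}, preprint, September 22, 2026, \texttt{github.com/openai/math}.

\bibitem{Santalo} L. A. Santal\'o, \emph{Un invariante af\'in para los cuerpos
convexos del espacio de $n$ dimensiones}, Portugal. Math. \textbf{8} (1949),
155--161.

\bibitem{SZ} M. W. Schmitt and G. M. Ziegler, \emph{Ten problems in geometry},
Shaping Space (M. Senechal, ed.), Springer, 2013, Chapter 22.

\bibitem{Schutt} C. Sch\"utt, \emph{The convex floating body and polyhedral
approximation}, Israel J. Math. \textbf{73} (1991), 65--77.

\bibitem{Stanley} R. P. Stanley, \emph{Decompositions of rational convex
polytopes}, Ann. Discrete Math. \textbf{6} (1980), 333--342.

\end{thebibliography}

\end{document}
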